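\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_{a}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\title{Multiplicative group actions and birational linearization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
We prove that every algebraic action of the multiplicative group on a
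complex affine space is conjugate to a linear action in the Cremona
group. This solves the birational linearization problem for
one-dimensional tori, whose biregular form has a negative answer.
More generally, two tori of the same dimension in the automorphism
group of any affine variety are birationally conjugate if they share a
subtorus of codimension one. The proof compares both quotients with a
birational invariant of the boundary at infinity. We give consequences
for tori of higher dimension and for connected solvable groups acting
on affine four-space.
\end{abstract}

\maketitle

\section{Introduction}

Kambayashi conjectured that an algebraic action of a reductive group on
a complex affine space becomes linear after a polynomial change of
coordinates \cite{Kambayashi}. For the multiplicative group, this was
proved by Gutwirth in dimension two \cite{Gutwirth} and by Kaliman,
Koras, Makar-Limanov, and Russell in dimension three \cite{KKMR}. It
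fails in dimension five. Indeed, there is an affine fourfold
\(W\not\simeq\Aff^{4}\) with \(W\times\Aff^{1}\simeq\Aff^{5}\)
\cite{OpenAI}, and the action which scales the last factor has fixed
locus \(W\).

In the birational form of the problem, studied by Popov
\cite{PopovSubgroups}, the new coordinates may be rational functions.
For a torus, such coordinates exist exactly when the field of
invariants is purely transcendental. Bia{\l}ynicki-Birula obtained them
when the general orbit has codimension at most two
\cite{BialynickiBirula}, which for the multiplicative group again means
dimension at most three. In higher dimension the field of invariants is
stably rational, and for actions by birational maps nothing more is
true. The examples of \cite{BCSS} provide an irrational variety \(Z\)
such that \(Z\times\Aff^{1}\) is rational, and scaling the last factor
gives a subgroup of a Cremona group that cannot be linearized. We show
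that this does not happen for actions by polynomial automorphisms.

The ground field is \(\CC\), and varieties are irreducible, reduced, and
quasi-projective. We write \(\CC[X]\) and \(\CC(X)\) for the regular and
the rational functions on \(X\). Isomorphisms of fields are over
\(\CC\). The additive and multiplicative groups are \(\Ga\) and \(\Gm\),
and from now on actions are given by morphisms. A torus in \(\Aut(X)\)
is an algebraic torus acting faithfully on \(X\). Two subgroups of
\(\Aut(X)\) are birationally conjugate if they are conjugate in the
group of birational automorphisms of \(X\). A subgroup of
\(\Aut(\Aff^{n})\) is linearizable if it is conjugate in
\(\Aut(\Aff^{n})\) to a group of linear maps, and birationally
linearizable if it is birationally conjugate to one.

\begin{theorem}\label{theorem:linearization}
Every action of \(\Gm\) on \(\Aff^{n}\) is birationally linearizable.
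If the action is faithful, then \(\CC(\Aff^{n})=\CC(y_{1},\ldots,y_{n})\)
for rational functions such that \(y_{1}\) has weight one and
\(y_{2},\ldots,y_{n}\) are invariant.
\end{theorem}

This is a special case of a conjugacy theorem which needs no assumption
on the singularities.

\begin{theorem}\label{theorem:conjugacy}
Let \(X\) be an affine variety, and let \(T_{1}\) and \(T_{2}\) be tori
of dimension \(r\geq 1\) in \(\Aut(X)\) which contain a common subtorus
of dimension \(r-1\). Then \(T_{1}\) and \(T_{2}\) are birationally
conjugate. In particular, all one-dimensional tori in \(\Aut(X)\) are
birationally conjugate.
\end{theorem}

The invariant in the proof is the boundary class of Kontsevich and
Tschinkel \cite[Section~4]{KontsevichTschinkel}. We compute it in a
fixed degree of the dimension-graded Grothendieck ring
\cite{NicaiseOttem}, using the lemma of Hu and Wu that cylinders can be
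discarded there \cite[Lemma~2.1]{HuWu}. In
Section~\ref{section:cylinders} we show that a fibration by affine
lines, on a variety projective over an affine base, decomposes the
boundary into a copy of the parameter space and a union of cylinders.
This extends the classical description of the boundary of an affine
ruled surface by trees of rational curves. The closest earlier result
on such parameter spaces is the theorem of Deveney and Finston that the
fields of invariants of \(\Ga\) on affine space are ruled
\cite{DeveneyFinston}. In Section~\ref{section:one-parameter} we pass
from \(\Gm\) to \(\Ga\) by taking the leading term of a derivation, as
Flenner and Zaidenberg do in \cite{FlennerZaidenberg}, and we treat the
additive actions which are trivial on the affine base. The two theorems
are proved in Section~\ref{section:conjugacy}. The last section concerns
tori of higher dimension on affine space, for which our results are
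partial.

\section{The boundary class}\label{section:boundary}

Let \(\ZZ[\Bir_{d}]\) be the free abelian group on the birational
classes \(\langle W\rangle\) of varieties of dimension \(d\). We use the
following invariant from \cite[Remark~2.5.4]{NicaiseOttem} and
\cite[Lemma~2.1]{HuWu}.

\begin{lemma}\label{lemma:beta}
For each \(d\geq 0\), one can attach an element
\(\beta_{d}(W)\in\ZZ[\Bir_{d}]\) to the isomorphism class of each
separated scheme \(W\) of finite type and dimension at most \(d\), with
the following properties.
\begin{enumerate}
\item If \(W'\subseteq W\) is closed, then
\(\beta_{d}(W)=\beta_{d}(W')+\beta_{d}(W\setminus W')\).
\item If \(W\) is a smooth projective variety of dimension \(d\), then
\(\beta_{d}(W)=\langle W\rangle\).
\item If \(W\simeq\Aff^{1}\times W'\), then \(\beta_{d}(W)=0\).
\end{enumerate}
\end{lemma}

By the first and third properties, whenever \(j+\dim W\leq d\) we have
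\begin{equation}\label{equation:products}
  \beta_{d}(\PP^{j}\times W)=\beta_{d}(W),\qquad
  \beta_{d}(\Gm^{j}\times W)=(-1)^{j}\beta_{d}(W).
\end{equation}
We call a variety strictly toroidal if it is a toroidal embedding
without self-intersection in the sense of \cite[Chapter~II]{KKMS}. Such
a variety is normal and Cohen--Macaulay, and it has rational
singularities.

\begin{lemma}\label{lemma:pullback}
Let \(g\colon P'\to P\) be a birational morphism of projective varieties
of dimension \(n\geq 1\). Suppose that \(P'\) is smooth and that \(P\)
is smooth or strictly toroidal. Then
\(\beta_{n-1}(g^{-1}(D))=\beta_{n-1}(D)\) for every closed subset
\(D\subsetneq P\).
\end{lemma}

\begin{proof}
Suppose first that \(P\) is smooth. The weak factorization theorem
\cite[Theorem~0.1.1]{AKMW} connects \(P'\) to \(P\) by blow-ups and
blow-downs with smooth centers, through smooth projective varieties
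which all map to \(P\). We may therefore assume that \(g\) is the
blow-up of a smooth center \(C\). Then \(g^{-1}(D)\) is obtained from
\(D\) by replacing \(C\cap D\) with a Zariski locally trivial projective
bundle over it. This bundle has dimension at most \(n-1\), so
\eqref{equation:products} applies.

Now let \(P\) be strictly toroidal. Any two resolutions are dominated by
a third. By the smooth case, we may thus take \(g\) to be the resolution
given by a projective nonsingular subdivision of the cone complex of
\(P\). Let \(S\) be a stratum with cone \(\sigma\), and let \(x\in S\)
be a closed point. The lattice \(\Lambda\) of Cartier divisors on the
star of \(S\) supported on the toroidal boundary has rank
\(\dim\sigma\). Local equations at \(x\) for a basis of \(\Lambda\)
define a morphism from a Zariski neighborhood \(U\) of \(x\) to the
toric variety \(V=\Spec\CC[\sigma^{\vee}\cap\Lambda]\). In a formal
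toric model at \(x\), these equations are monomials times units. Hence,
after shrinking \(U\), the morphism is smooth and \(S\cap U\) is the
fiber over the torus-fixed point of \(V\). By the construction of \(g\),
its restriction over \(U\) is the base change of the toric modification
of \(V\) defined by the subdivision of \(\sigma\).

It follows that, for a locally closed \(W\subseteq D\cap S\cap U\), the
inverse image \(g^{-1}(W)\) is partitioned into the products
\(\Gm^{\dim\sigma-\dim\tau}\times W\). Here \(\tau\) runs over the cones
of the subdivision whose relative interiors lie in that of \(\sigma\).
These relative interiors partition the relative interior of \(\sigma\),
so the Euler characteristic with compact supports gives
\[
  \sum_{\tau}(-1)^{\dim\sigma-\dim\tau}=1.
\]
Thus \(\beta_{n-1}(g^{-1}(W))=\beta_{n-1}(W)\) by
\eqref{equation:products}. Finally, \(D\) is a finite disjoint union of
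such sets \(W\).
\end{proof}

Let \(M\) be a variety of dimension \(n\geq 1\). Choose a smooth
projective variety \(P\), an open subset \(M'\subseteq P\), and a proper
birational morphism \(M'\to M\). The boundary class of \(M\) is
\[
  \partial M=\beta_{n-1}(P\setminus M')\in\ZZ[\Bir_{n-1}].
\]
When \(P\setminus M'\) is a simple normal crossings divisor, inclusion
and exclusion identify this with the alternating sum used in
\cite[Section~4]{KontsevichTschinkel}.

\begin{lemma}\label{lemma:independence}
The class \(\partial M\) depends only on \(M\).
\end{lemma}

\begin{proof}
Given two choices \(M'_{i}\subseteq P_{i}\), take a smooth projective
model \(P\) of \(\CC(M)\) which dominates both \(P_{i}\). By properness,
a valuation of \(\CC(M)\) over \(\CC\) has its center in \(M'_{i}\) if
and only if it has a center on \(M\). Every point of \(P\) is the center
of a valuation, so \(M'_{1}\) and \(M'_{2}\) have the same inverse image
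in \(P\). Apply Lemma~\ref{lemma:pullback} to their complements.
\end{proof}

\section{Fibrations by affine lines}\label{section:cylinders}

We begin with the curves that will occur as fibers of the boundary.

\begin{lemma}\label{lemma:trees}
Let \(F\) be a field of characteristic zero. Let \(C\) be a reduced,
geometrically connected, projective \(F\)-scheme of dimension at most
one with \(H^{1}(C,\cO_{C})=0\), and let \(p\in C(F)\). Then
\(C\setminus\{p\}\) has a finite partition into locally closed
subschemes, each isomorphic to the affine line over a finite extension
of \(F\).
\end{lemma}

\begin{proof}
Pass first to an algebraic closure of \(F\). Every closed subscheme of
\(C\) has vanishing \(H^{1}\), so each nonempty connected reduced one
has \(\chi(\cO)=1\). In particular, the one-dimensional components of
\(C\) are projective lines. If two connected reduced closed subschemes
\(C'\) and \(C''\) have nonempty finite intersection, then
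\[
  1=\chi(\cO_{C'\cup C''})=2-\operatorname{length}(C'\cap C''),
\]
so they meet in a single point.

Put \(C_{0}=\{p\}\), and let \(C_{j+1}\) be the union of \(C_{j}\) and
the components of \(C\) which meet it. These sets are connected, and
they exhaust \(C\). A component \(\Gamma\) added at this step meets
\(C_{j}\) in one point. Another added component cannot meet \(\Gamma\)
outside \(C_{j}\), since it would meet \(C_{j}\cup\Gamma\) twice. Hence
\(C_{j+1}\setminus C_{j}\) is a disjoint union of affine lines.

The filtration is Galois invariant and descends to \(F\). Each connected
component of \(C_{j+1}\setminus C_{j}\) over \(F\) is a form of the
affine line over its field of constants. In characteristic zero such a
form is trivial, since its smooth completion has genus zero and the
point at infinity is rational.
\end{proof}

\begin{proposition}\label{proposition:cylinder}
Let \(M\) be a variety with a projective morphism
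\(\pi\colon M\to\Aff^{N}\). Suppose that \(M\) has a nonempty open
subset isomorphic to \(Z\times\Aff^{1}\), and that \(\pi\) is
nonconstant on \(\{z\}\times\Aff^{1}\) for general \(z\in Z\). Then
\(\partial M=\langle Z\rangle\).
\end{proposition}

\begin{proof}
Let \(n=\dim M\) and \(K=\CC(Z)\), and let \(t\) be the coordinate on
\(\Aff^{1}\). Embed \(M\) over \(\Aff^{N}\) as a closed subvariety of
some \(\Aff^{N}\times\PP^{l}\), and let \(\overline{M}\) be its closure
in \(\PP^{N}\times\PP^{l}\). Thus \(M\) is the inverse image of
\(\Aff^{N}\) in \(\overline{M}\).

We use the following theorem of Abramovich and Karu
\cite[Theorem~2.1 and Proposition~4.4]{AbramovichKaru}; see also
\cite[Theorem~1.1]{ADK}. After projective birational modifications of
source and target, a surjective morphism of projective varieties with
geometrically integral generic fiber becomes an equidimensional morphism
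from a strictly toroidal variety to a smooth variety. Apply it to the
graph of the rational map from \(\overline{M}\) to a projective model of
\(Z\). We obtain a strictly toroidal projective variety \(P\), a
birational morphism \(P\to\overline{M}\), and a morphism
\(f\colon P\to B\) with one-dimensional fibers, where \(B\) is a smooth
projective model of \(K\). Since \(P\) is Cohen--Macaulay, \(f\) is
flat.

Let \(A\) be the pullback to \(P\) of the hyperplane at infinity in
\(\PP^{N}\), and let \(D\) be its support. Then \(P\setminus D\) is
proper over \(M\). Lemma~\ref{lemma:pullback}, applied to a resolution
of \(P\), gives
\begin{equation}\label{equation:boundary}
  \partial M=\beta_{n-1}(D).
\end{equation}
The generic fiber of \(f\) is a normal projective curve with function
field \(K(t)\), so it is \(\PP^{1}_{K}\). The coordinates of \(\pi\) lie
in \(K[t]\), and not all of them lie in \(K\). Hence \(D\) meets the
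generic fiber precisely in the point \(t=\infty\).

Let \(b\) be any point of the scheme \(B\), and let \(D_{b}\) be the
reduced fiber of \(D\) over \(b\). We check that \(D_{b}\) satisfies the
hypotheses of Lemma~\ref{lemma:trees} over the residue field
\(\kappa(b)\). We may assume that \(b\) is not the generic point. The
regular local ring \(\cO_{B,b}\) is dominated by a valuation ring of
\(K\) with residue field \(\kappa(b)\). Since \(D\) is proper over
\(B\), the point \(t=\infty\) specializes to a \(\kappa(b)\)-point of
\(D_{b}\).

Choose a smooth projective variety which maps birationally over \(B\) to
both \(P\) and \(B\times\PP^{1}\). Both have rational singularities, so
\(R^{1}f_{*}\cO_{P}=0\). As the fibers of \(f\) have dimension one,
\(R^{1}f_{*}\) is right exact on coherent sheaves. Localizing at \(b\),
we get \(H^{1}(D_{b},\cO_{D_{b}})=0\).

For connectedness, choose an algebraically closed field \(\Omega\) and a
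morphism \(\Spec\Omega[[s]]\to B\) which takes the closed point to \(b\)
and the generic point to the generic point. The base change of \(P\) is
flat with generic fiber a projective line, so it is integral. Let \(Y\)
be a projective resolution of this two-dimensional scheme. Its closed
fiber \(Y_{0}\) is connected and maps onto the geometric fiber of \(f\)
over \(b\). The pullback \(A_{Y}\) of \(A\) is an effective divisor with
nonnegative degree on each component of \(Y_{0}\). Its support consists
of the section \(\Sigma\) defined by \(t=\infty\) and some components of
\(Y_{0}\).

Suppose that the intersection of this support with \(Y_{0}\) is
disconnected. Since \(\Sigma\) meets \(Y_{0}\) in one point, some
connected component of the intersection is disjoint from \(\Sigma\). Let
\(E\neq 0\) be the part of \(A_{Y}\) supported on it. Then \(E\) is
disjoint from \(A_{Y}-E\), so
\[
  E^{2}=A_{Y}\cdot E\geq 0.
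\]
The intersection form on the components of \(Y_{0}\) is negative
semidefinite, and its isotropic vectors are the multiples of \(Y_{0}\)
\cite[Theorem~9.1.23]{Liu}. Thus the support of \(E\) is all of
\(Y_{0}\) and meets \(\Sigma\), a contradiction. The intersection is
therefore connected. It maps onto \(D_{b}\otimes_{\kappa(b)}\Omega\), so
\(D_{b}\) is geometrically connected.

Let \(W\) be the closure of \(b\) in \(B\). The partition of \(D_{b}\)
from Lemma~\ref{lemma:trees} spreads out over a dense open subset
\(W^{\circ}\subseteq W\). It partitions \(D\cap f^{-1}(W^{\circ})\) into
one copy of \(W^{\circ}\) and finitely many products
\(\Aff^{1}\times W_{i}\). All these pieces lie in \(D\) and so have
dimension at most \(n-1\). Lemma~\ref{lemma:beta} gives
\[
  \beta_{n-1}\bigl(D\cap f^{-1}(W^{\circ})\bigr)=\beta_{n-1}(W^{\circ}).
\]
By noetherian induction on the closed subsets of \(B\), we conclude that
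\(\beta_{n-1}(D)=\beta_{n-1}(B)=\langle B\rangle\). Together with
\eqref{equation:boundary}, this proves the proposition.
\end{proof}

\section{One-parameter groups of graded automorphisms}
\label{section:one-parameter}

We use two classical facts. If a connected solvable linear algebraic
group \(G\) acts on a variety \(M\), then \(\CC(M)\) is purely
transcendental over \(\CC(M)^{G}\)
\cite{Matsumura}, \cite[Theorem~1]{PopovSplitting}. By the generalized
L\"uroth theorem, an intermediate field of transcendence degree one in a
purely transcendental extension is itself purely transcendental
\cite{Igusa}.

\begin{lemma}\label{lemma:two-dimensional}
Let a connected linear algebraic group \(G\) of dimension two act on a
variety \(M\). Let \(H_{1}\) and \(H_{2}\) be closed connected subgroups
of dimension one which act nontrivially. Then
\(\CC(M)^{H_{1}}\simeq\CC(M)^{H_{2}}\).
\end{lemma}

\begin{proof}
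The group \(G\) is solvable, so \(\CC(M)\) is purely transcendental over
\(\CC(M)^{G}\), of degree at most two. Both fields \(\CC(M)^{H_{i}}\)
have transcendence degree \(\dim M-1\) over \(\CC\). They therefore have
the same transcendence degree over \(\CC(M)^{G}\), and it is zero or
one. In the first case both are equal to \(\CC(M)^{G}\). In the second
case both are simple transcendental extensions of it.
\end{proof}

For the rest of this section, let \(R=\bigoplus_{m\geq 0}R_{m}\) be a
finitely generated graded \(\CC\)-algebra which is a domain, with
\(R_{1}\neq 0\). The variety \(M=\Proj R\) is projective over the affine
variety \(\Spec R_{0}\). Put \(L=\CC(M)\). We call a derivation or an
automorphism of \(R\) graded if it preserves each \(R_{m}\).

A nonzero graded locally nilpotent derivation \(\delta\) generates an
action of \(\Ga\) on \(M\), whose field of invariants is the kernel
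\(L^{\delta}\) of \(\delta\) on \(L\). This action is nontrivial.
Indeed, there is a homogeneous element \(a\) with \(\delta a\neq 0\) and
\(\delta^{2}a=0\), and then \(a/\delta a\in L\) has derivative one.

\begin{proposition}\label{proposition:derivations}
If \(\delta_{1}\) and \(\delta_{2}\) are nonzero graded locally
nilpotent derivations of \(R\), then
\(L^{\delta_{1}}\simeq L^{\delta_{2}}\).
\end{proposition}

\begin{proof}
For commuting derivations, this is Lemma~\ref{lemma:two-dimensional}
with \(G=\Ga^{2}\). Call a derivation vertical if it vanishes on
\(R_{0}\), and horizontal otherwise.

Let \(\delta\) be a horizontal graded locally nilpotent derivation.
Choose \(a\in R_{0}\) such that \(c=\delta a\) is nonzero and
\(\delta c=0\). The element \(t=a/c\) has degree zero and satisfies
\(\delta t=1\). Hence
\begin{equation}\label{equation:slice}
  R[c^{-1}]=R'[t],\qquad \delta=\partial/\partial t,
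\end{equation}
where \(R'\) is the kernel of \(\delta\) on \(R[c^{-1}]\). The graded
algebra \(R'\simeq R[c^{-1}]/(t)\) is finitely generated. The open
subset \(c\neq 0\) of \(M\) is \(Z\times\Aff^{1}\) with \(Z=\Proj R'\)
and \(\CC(Z)=L^{\delta}\). The function \(a=ct\) belongs to \(R_{0}\)
and is nonconstant on the lines \(\{z\}\times\Aff^{1}\). Embed
\(\Spec R_{0}\) in an affine space and apply
Proposition~\ref{proposition:cylinder}. It gives
\(\langle Z\rangle=\partial M\), which is independent of \(\delta\).
This settles the case of two horizontal derivations.

Suppose next that \(\delta_{1}\) and \(\delta_{2}\) are vertical. Let
\(F\) be the fraction field of \(R_{0}\), and put
\(R_{F}=R\otimes_{R_{0}}F\). This algebra is generated by finitely many
of its homogeneous components, each of finite dimension over \(F\). Its
graded automorphisms therefore form a linear algebraic group \(G\) over
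\(F\), and each \(\delta_{i}\) generates a connected unipotent
\(F\)-subgroup. Since \(F\) is perfect, the maximal connected unipotent
\(F\)-subgroups of \(G\) are conjugate under \(G(F)\)
\cite[Section~8]{BorelTits}. Thus, for some \(g\in G(F)\), the
derivations \(\delta_{1}\) and \(\delta_{2}'=g\delta_{2}g^{-1}\) lie in
the Lie algebra of one unipotent \(F\)-subgroup. Choose a nonzero
element \(\eta\) in the center of this Lie algebra. It is a graded
locally nilpotent \(F\)-derivation of \(R_{F}\). After multiplying
\(\eta\) and \(\delta_{2}'\) by a nonzero element of \(R_{0}\), we may
assume that they preserve \(R\). This changes neither their kernels nor
the fact that \(\eta\) commutes with \(\delta_{1}\) and \(\delta_{2}'\).
Since \(g\) induces an automorphism of \(L\), we obtain
\[
  L^{\delta_{1}}\simeq L^{\eta}\simeq L^{\delta_{2}'}
  \simeq L^{\delta_{2}}.
\]

Finally, let \(\delta_{1}\) be horizontal and \(\delta_{2}\) vertical,
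and use \eqref{equation:slice} for \(\delta_{1}\). The derivation
\(\delta_{2}\) annihilates \(c\) and \(t\), and it is locally nilpotent
on \(R'[t]\). For \(x\in R'\) write
\[
  \delta_{2}(x)=\sum_{j=0}^{e}t^{j}\eta_{j}(x),
\]
where the \(\eta_{j}\) are graded derivations of \(R'\) vanishing on
\(R'_{0}\), and \(\eta_{e}\neq 0\). The coefficient of \(t^{ie}\) in
\(\delta_{2}^{i}(x)\) is \(\eta_{e}^{i}(x)\), so \(\eta_{e}\) is locally
nilpotent. Extend it to \(R'[t]\) by \(\eta_{e}(t)=0\). For large \(l\),
the derivation \(\eta=c^{l}\eta_{e}\) preserves \(R\). It is nonzero,
graded, vertical, and locally nilpotent, and it commutes with
\(\delta_{1}\). The commuting case and the vertical case give
\(L^{\delta_{1}}\simeq L^{\eta}\simeq L^{\delta_{2}}\).
\end{proof}

\begin{proposition}\label{proposition:multiplicative}
Let \(\lambda_{1}\) and \(\lambda_{2}\) be actions of \(\Gm\) on \(R\)
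by graded automorphisms, both nontrivial on \(M\). Then
\(L^{\lambda_{1}}\simeq L^{\lambda_{2}}\).
\end{proposition}

\begin{proof}
If the actions commute, apply Lemma~\ref{lemma:two-dimensional} with
\(G=\Gm^{2}\). Otherwise we use the leading term argument of
\cite{FlennerZaidenberg}. Let \(\theta\) be the derivation of \(R\)
which generates \(\lambda_{2}\). Since \(R\) is finitely generated,
\(\theta\) is a finite sum of graded derivations \(\theta_{j}\), where
\(\theta_{j}\) shifts the \(\lambda_{1}\)-weights by \(j\). We have
\(\theta\neq\theta_{0}\), because the actions do not commute. Replacing
\(\lambda_{1}\) by its inverse if necessary, we may assume that the
largest \(e\) with \(\theta_{e}\neq 0\) is positive.

Let \(x\in R\) have \(\lambda_{1}\)-weight \(w\). Then
\(\theta_{e}^{i}(x)\) is the component of weight \(w+ie\) of
\(\theta^{i}(x)\). All the elements \(\theta^{i}(x)\) lie in one
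finite-dimensional \(\lambda_{2}\)-invariant subspace, and only finitely
many \(\lambda_{1}\)-weights occur in the elements of this subspace.
Hence \(\theta_{e}^{i}(x)=0\) for large \(i\). So
\(\delta_{1}=\theta_{e}\) is a nonzero graded locally nilpotent
derivation. It is homogeneous for \(\lambda_{1}\), and the two together
define an action of a group \(\Ga\rtimes\Gm\) on \(M\).
Lemma~\ref{lemma:two-dimensional} gives
\(L^{\lambda_{1}}\simeq L^{\delta_{1}}\).

Exchanging the two actions, we find a nonzero graded locally nilpotent
derivation \(\delta_{2}\) with \(L^{\lambda_{2}}\simeq L^{\delta_{2}}\).
Proposition~\ref{proposition:derivations} completes the proof.
\end{proof}

\section{Birational conjugacy of tori}\label{section:conjugacy}

We recall why a torus is determined birationally by its invariants;
compare \cite[Section~2]{PopovSubgroups}. Let \(X\) be an affine
variety, and let \(T\) be a torus of dimension \(r\) in \(\Aut(X)\). The
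algebra \(\CC[X]\) is the sum of its weight spaces \(\CC[X]_{\chi}\),
and the weights generate the character lattice because the action is
faithful. Choose nonzero rational functions \(y_{1},\ldots,y_{r}\) which
are eigenvectors of \(T\) and whose weights form a basis of this
lattice. Every eigenvector is an invariant times a Laurent monomial in
the \(y_{j}\), and distinct monomials have distinct weights. Hence
\begin{equation}\label{equation:splitting}
  \CC(X)=\CC(X)^{T}(y_{1},\ldots,y_{r}),
\end{equation}
with the \(y_{j}\) algebraically independent over \(\CC(X)^{T}\), and
\(T\) is the group of all rescalings of the \(y_{j}\). If two tori have
isomorphic fields of invariants, they have the same dimension, and the
isomorphism extends to an automorphism of \(\CC(X)\) which matches their
functions \(y_{j}\). The tori are then birationally conjugate.

\begin{proof}[Proof of Theorem~\ref{theorem:conjugacy}]
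Let \(T_{0}\) be the common subtorus, and write
\(T_{i}=T_{0}\times H_{i}\) with \(H_{i}\simeq\Gm\). Choose finitely
many generators of the field \(L=\CC(X)^{T_{0}}\). Their common
denominators, together with zero, form a nonzero \(T_{0}\)-invariant
ideal of \(\CC[X]\). This ideal contains an eigenvector of \(T_{0}\),
say of weight \(\chi\). Each generator is thus a quotient of two
elements of \(\CC[X]_{\chi}\). With an indeterminate \(u\), put
\[
  R=\bigoplus_{m\geq 0}\CC[X]_{m\chi}\,u^{m}.
\]
This is the algebra of invariants of \(T_{0}\) on \(\CC[X][u]\), where
\(u\) has weight \(-\chi\). It is therefore a finitely generated graded
domain. Moreover \(R_{1}\neq 0\), and the function field of \(\Proj R\)
is \(L\).

Each \(H_{i}\) commutes with \(T_{0}\), so it acts on \(R\) by graded
automorphisms, with \(L^{H_{i}}=\CC(X)^{T_{i}}\). By
\eqref{equation:splitting}, this field has smaller transcendence degree
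than \(L\), so the action on \(\Proj R\) is nontrivial.
Proposition~\ref{proposition:multiplicative} gives
\(\CC(X)^{T_{1}}\simeq\CC(X)^{T_{2}}\). Hence \(T_{1}\) and \(T_{2}\)
are birationally conjugate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:linearization}]
We may assume that the action is nontrivial. Its image is then a
one-dimensional torus \(T\) in \(\Aut(\Aff^{n})\). By
Theorem~\ref{theorem:conjugacy}, it is birationally conjugate to the
torus which scales the first coordinate. In particular,
\(\CC(\Aff^{n})^{T}=\CC(y_{2},\ldots,y_{n})\) for suitable invariants,
and \eqref{equation:splitting} supplies \(y_{1}\).
\end{proof}

\section{Groups of higher dimension on affine space}

By \eqref{equation:splitting}, a torus in \(\Aut(\Aff^{n})\) is
birationally linearizable as soon as its field of invariants is purely
transcendental over \(\CC\).

\begin{corollary}\label{corollary:codimension-one}
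A torus in \(\Aut(\Aff^{n})\) which contains a linearizable subtorus of
codimension one is birationally linearizable.
\end{corollary}

\begin{proof}
Let \(r\) be the dimension of the torus, so that \(r\leq n\). After a
polynomial change of coordinates, the subtorus consists of diagonal
matrices. It lies in a diagonal torus of dimension \(r\), and
Theorem~\ref{theorem:conjugacy} applies.
\end{proof}

Popov showed that a torus of dimension \(r\) in a Cremona group becomes
linearizable there after \(r\) variables are added
\cite[Section~2]{PopovSubgroups}. For regular actions, fewer variables
suffice.

\begin{corollary}\label{corollary:stabilization}
Let \(T\) be a torus of dimension \(r\geq 1\) in \(\Aut(\Aff^{n})\). Its
action on \(\Aff^{n}\times\Aff^{r-1}\) through the first factor is
birationally linearizable.
\end{corollary}

\begin{proof}
Write \(K=\CC(\Aff^{n})^{T}\) and use \eqref{equation:splitting}. The
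subgroup of \(T\) which scales only \(y_{1}\) has field of invariants
\(K(y_{2},\ldots,y_{r})\). This field is purely transcendental over
\(\CC\) by Theorem~\ref{theorem:linearization}, and it is isomorphic to
\(\CC(\Aff^{n}\times\Aff^{r-1})^{T}\).
\end{proof}

For \(n\geq 5\), the Cremona group of rank \(n\) contains tori of
dimension \(n-3\) which are not conjugate to linear ones
\cite[Section~2]{PopovSubgroups}. They cannot be realized by regular
actions with closed general orbits.

\begin{proposition}\label{proposition:codimension-three}
Let \(T\) be a torus of dimension \(n-3\) in \(\Aut(\Aff^{n})\) whose
general orbit is closed. Then \(T\) is birationally linearizable.
\end{proposition}

\begin{proof}
Give the character lattice of \(T\) a total order compatible with
addition. Let \(\delta\) be the nonzero component of highest weight of a
coordinate partial derivative. Comparing highest components of iterates
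shows that \(\delta\) is locally nilpotent. We obtain an action of a
group \(G=\Ga\rtimes T\) with \(\Ga\) acting nontrivially. If the
general orbit of \(G\) had dimension \(n-3\), it would equal the closed
\(T\)-orbit that it contains. This is impossible, since a morphism from
\(\Aff^{1}\) to a torus is constant. Hence \(\CC(\Aff^{n})^{G}\) has
transcendence degree two, and it is purely transcendental by
Castelnuovo's theorem. The field \(\CC(\Aff^{n})^{T}\) is a simple
transcendental extension of it, by the two facts recalled at the start
of Section~\ref{section:one-parameter}.
\end{proof}

A subgroup of \(\Aut(\Aff^{n})\) is rationally triangulable if one can
write \(\CC(\Aff^{n})=\CC(y_{1},\ldots,y_{n})\) so that it preserves
each subfield \(\CC(y_{1},\ldots,y_{i})\). Popov proved that a connected
solvable linear algebraic group has this property exactly when its field
of invariants is purely transcendental, and that this always holds for
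\(n=3\) \cite{PopovBass}.

\begin{corollary}\label{corollary:four-space}
Every connected solvable linear algebraic group acting on \(\Aff^{4}\)
is rationally triangulable. Every torus in \(\Aut(\Aff^{4})\) is
birationally linearizable.
\end{corollary}

\begin{proof}
It suffices to show that the field of invariants of such a group \(G\)
is purely transcendental. This is clear for a trivial action, and it
follows from the theorems of L\"uroth and Castelnuovo if the general
orbit has dimension at least two. Suppose that the general orbit is a
curve. The group \(G\) is generated by subgroups isomorphic to \(\Ga\)
or \(\Gm\). One of them acts nontrivially, and it has the same rational
invariants as \(G\). For \(\Ga\), the assertion is the four-dimensional
case of the theorem of Deveney and Finston \cite{DeveneyFinston}. For
\(\Gm\), it is Theorem~\ref{theorem:linearization}.
\end{proof}

\begin{remark}
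We do not know whether every torus of dimension \(r\) in
\(\Aut(\Aff^{n})\) is birationally linearizable when
\(2\leq r\leq n-3\). Scaling the coordinates of the second factor shows
that a positive answer would imply the rationality of every variety
\(Z\) with \(Z\times\Aff^{r}\simeq\Aff^{n}\). The boundary class lies in
dimension \(n-1\), and in this situation it gives only the rationality
of \(Z\times\Aff^{r-1}\).
\end{remark}

\end{document}
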